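\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\tp}{\mathsf{t}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{The largest product-free subsets of special linear groups via spectra of graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how large a subset of $\SL_n(\F_q)$ can be if the equation $ab=c$ has no solution in it. For fixed $n\ge14$ and $q\to\infty$, the maximum density is $(1+o(1))q^{-(n-1)/2}$ when $n$ is odd and $(\frac14+o(1))q^{-(n-2)/2}$ when $n$ is even. In even dimensions this exceeds Kedlaya's lower bound by a factor of order $\sqrt q$.
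\end{abstract}

\section{Introduction}

The aim of this paper is to find the density at which the equation $ab=c$ becomes solvable in every subset of a special linear group over a finite field. The answer turns out to depend on the parity of the dimension. We begin with the history of the problem and the origin of our method.

A subset $A$ of a finite group $\Gamma$ is \emph{product-free} if there are no $a,b,c\in A$ with $ab=c$. Let $\beta(\Gamma)$ be the largest value of $|A|/|\Gamma|$ over such sets. Babai and S\'os (\cite{bs}) asked whether $\beta(\Gamma)$ is bounded away from zero. Kedlaya (\cite{k1}) showed that $\beta(\Gamma)\gtrsim m^{-1/2}$ if $\Gamma$ has a subgroup of index $m>1$. Here $X\lesssim Y$ and $Y\gtrsim X$ stand for $X=O(Y)$. Using the spectra of Cayley graphs, Gowers (\cite{g}) answered the question in the negative: $\beta(\Gamma)\le\delta^{-1/3}$, where $\delta$ is the least degree of a non-trivial irreducible representation. For special linear groups these results give
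\begin{equation}\label{old}
q^{-(n-1)/2}\lesssim\beta(\SL_n(\F_q))\lesssim q^{-(n-1)/3}.
\end{equation}
Kedlaya (\cite{k2}) raised the problem of closing the gap between the exponents $1/2$ and $1/3$.

For alternating groups, Eberhard (\cite{e}) showed that Kedlaya's bound is correct up to logarithmic factors. Keevash, Lifshitz and Minzer (\cite{klm}) then determined the extremal sets. For $\SL_n(\F_q)$, Evra, Kindler and Lifshitz (\cite{evkl}) proved that a large product-free set has increased density on a set obtained by prescribing the images of a few vectors and covectors. We know of no published improvement of either exponent in (\ref{old}). In this paper we obtain an asymptotic formula for every $n\ge14$. When $n$ is even, neither exponent in (\ref{old}) is the right one.

Two of our estimates resemble the method of Vinh (\cite{v}) for norm, bilinear and quadratic equations. One encodes the equation in a graph, uses the spectrum to control its edges, and then pins a vertex and applies the Cauchy--Schwarz inequality to a second moment. We work with the graph with edges $x\to gx$, $g\in A$, on the non-zero vectors of $\F_q^n$. The pinned second moments are Lemmas \ref{pinned} and \ref{avoid}.

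We also borrow several ideas from the work on alternating groups. The reduction to the permutation representation, and the separation of a non-negative part of the resulting matrix, appear in \cite{e}, where the reduction is credited to Ellis and Green. The plan of finding many dense cosets of stabilizers, and showing that they have a common centre, is that of \cite{klm}. Lemma \ref{fourth} is a degree-one form of the hypercontractive inequality of Ellis, Kindler and Lifshitz (\cite{elkl}). We prove it directly because the power of $q$ matters here.

\section{Statement of results}

\subsection{The largest product-free sets}

Our main result is the following.

\begin{theorem}\label{main}
Fix $n\ge14$, and let $\Gamma$ be $\SL_n(\F_q)$ or $\PSL_n(\F_q)$. As $q\to\infty$ through prime powers,
\[
\beta(\Gamma)=\begin{cases}
(1+o(1))\,q^{-(n-1)/2}&\text{if $n$ is odd,}\\
(\frac14+o(1))\,q^{-(n-2)/2}&\text{if $n$ is even.}
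\end{cases}
\]
\end{theorem}

The order of magnitude is uniform in both parameters.

\begin{theorem}\label{order}
Let $n=4$ or $n\ge14$, let $q$ be any prime power, and let $\Gamma$ be $\SL_n(\F_q)$ or $\PSL_n(\F_q)$. Then, with absolute implied constants,
\[
q^{-\lfloor(n-1)/2\rfloor}\lesssim\beta(\Gamma)\lesssim q^{-\lfloor(n-1)/2\rfloor}.
\]
\end{theorem}

The lower bounds hold for all $n\ge4$. We do not settle the cases $n=2,3$ and $5\le n\le13$.

\subsection{Pinned sets}

From now on $G=\SL_n(\F_q)$, $V=\F_q^n$, $V^*=V\setminus\{0\}$ and $N=q^n$. We write $\mu(B)=|B|/|G|$ for $B\subset G$, and $g^\dagger=(g^\tp)^{-1}$. For $x_0\in V^*$ and $S\subset V^*$, define the \emph{pinned set}
\[
\K(x_0,S)=\{g\in G:\ gx_0\in S,\ gS\cap S=\emptyset\}.
\]
It is product-free: if $a,b$ belong to it, then $abx_0\in aS$, so $abx_0\notin S$. Kedlaya (\cite{k1}) introduced these sets and chose $S$ at random. We show that they account for all large product-free sets.

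\begin{theorem}\label{structure}
Fix $c>0$. Let $n\ge14$, and let $A\subset G$ be product-free with $\mu(A)\ge cq^{-(n-1)/2}$. Then one of $A$, $A^{-1}$, $A^\dagger$, $(A^\dagger)^{-1}$ has all but $o(|A|)$ of its elements in a single pinned set, as $q^n\to\infty$.
\end{theorem}

We then solve the extremal problem for pinned sets. The sets $S$ that we use are built from a subspace through $x_0$.

\begin{theorem}\label{extremal}
For $n\ge4$, let $\beta^*=\max_{x_0,S}\mu(\K(x_0,S))$. Then $\beta^*$ lies between two absolute positive constant multiples of $q^{-\lfloor(n-1)/2\rfloor}$. For fixed $n$ and $q\to\infty$, the quantity $q^{\lfloor(n-1)/2\rfloor}\beta^*$ tends to $1$ if $n$ is odd and to $1/4$ if $n$ is even. The lower bounds are attained by sets $S$ invariant under non-zero scalars.
\end{theorem}

These two theorems imply the first two. Indeed, if $S$ is invariant under scalars, then $\K(x_0,S)$ is a union of cosets of the centre, so its image in $\PSL_n(\F_q)$ is product-free and has the same density. Taking preimages gives $\beta(\PSL_n(\F_q))\le\beta(G)$. For $n\ge14$, Theorem \ref{structure} gives $\beta(G)\le(1+o(1))\beta^*$, and bounded values of $q^n$ only affect the constant in Theorem \ref{order}. For $n=4$, the upper bound is the one in (\ref{old}).

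\section{Properties of Schreier graphs}

We recall two known results.

\begin{theorem}[{\cite[Theorem 3.3]{g}}]\label{gowers}
Suppose that every non-trivial irreducible representation of a finite group has degree at least $\delta$. If $B_1,B_2,B_3$ are subsets with $B_1B_2\cap B_3=\emptyset$,then the product of their densities is at most $1/\delta$.
\end{theorem}

\begin{theorem}[\cite{tz}]\label{tzthm}
Let $n\ge7$ and $D=(q^n-q)/(q-1)$. The permutation representation of $G$ on $V$ is the sum of two trivial representations and $q-1$ inequivalent irreducible ones of degree $D$ or $D+1$, called the Weil representations. Every other non-trivial irreducible representation has degree at least
\[
\frac{(q^n-1)(q^{n-1}-q^2)}{(q-1)(q^2-1)}\ge q^{2n-4}.
\]
\end{theorem}

In Sections 3 to 5 we assume that $n\ge14$, and we put $h=q^{(n-1)/2}$ and $\omega=\log h$. We take $h$ to be large. We shall often use
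\begin{equation}\label{sizes}
q\le h^{2/13},\qquad h^2(q-1)\le N-1,\qquad h^2\le D\le2h^2.
\end{equation}
By the two theorems above, a product-free subset of $G$ has density at most $h^{-2/3}$.

Our matrices are indexed by $V\times V$, and a matrix defined on $V^*\times V^*$ is extended by zero. We use the entrywise inner product $\langle\cdot,\cdot\rangle$, its norm $\|\cdot\|$, and the largest absolute entry $|\cdot|_\infty$. Recall that $|\tr(R_1R_2R_3)|\le\|R_1\|\|R_2\|\|R_3\|$. A matrix, or a subset of $V^*\times V^*$, is \emph{homogeneous} if it is invariant under $(y,x)\mapsto(ty,tx)$ for all $t\in\F_q^*$. Let $\cP\subset V^*$ contain one vector from each one-dimensional subspace.

The Schreier graph of a non-empty set $B\subset G$ has an edge $x\to gx$ for every $x\in V^*$ and $g\in B$. For $x,y\in V^*$, put
\[
d_B(y,x)=\Pr_{g\in G}(g\in B\mid gx=y),\qquad
H_B(y,x)=\frac{d_B(y,x)}{(N-1)\mu(B)}.
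\]
Thus $H_B$ is the transition matrix of this graph. Let $J=H_G$ and
\[
M_B=h(H_B-J).
\]
This matrix is homogeneous, and all its entries are at least $-h/(N-1)$.

Let $U_g$ be the permutation matrix with ones in the positions $(gx,x)$. Let $\Pi$ be the orthogonal projection onto the functions on $V$ which vanish at $0$ and have sum zero. Then $M_B=h\,\E_{g\in B}U_g\Pi$, and $g\mapsto U_g\Pi$ acts on the range of $\Pi$ as the sum of the Weil representations.

\begin{lemma}\label{trace}
For every non-empty $B\subset G$ we have $\|M_B\|^2\le1/\mu(B)$. If $B_1,B_2,B_3$ are subsets of a product-free set, each of density at least $h^{-11/10}$ in $G$, then
\[
Dh^{-3}\tr(M_{B_1}M_{B_2}M_{B_3}^\tp)=-1+o(1).
\]
In particular, this trace is at most $-h/4$.
\end{lemma}

\begin{proof}
For an irreducible unitary representation $\pi$, put $\pi(B)=\E_{g\in B}\pi(g)$. Parseval's identity says that $\sum_\pi\dim\pi\,\|\pi(B)\|^2=1/\mu(B)$. This gives the first claim, since $D\ge h^2$. As $B_1B_2\cap B_3=\emptyset$, we also have
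\[
\sum_\pi\dim\pi\,\tr\big(\pi(B_1)\pi(B_2)\pi(B_3)^*\big)=0.
\]
The trivial representation contributes $1$. By Parseval's identity and the Cauchy--Schwarz inequality, the representations of degree at least $q^{2n-4}$ contribute at most
\[
q^{2-n}\big(\mu(B_1)\mu(B_2)\mu(B_3)\big)^{-1/2}\le qh^{-2+33/20}=o(1)
\]
in absolute value. Replacing the degree $D+1$ by $D$ in the remaining terms changes their sum by at most $h^{-3+33/20}$.
\end{proof}

Fix a non-trivial additive character $\psi$ of $\F_q$. Let $F(\eta,y)=N^{-1/2}\psi(\eta\cdot y)$, and put $\widehat R=FRF^*$. The unitary matrix $F$ commutes with $\Pi$, and $FU_gF^*=U_{g^\dagger}$. Hence
\begin{equation}\label{dual}
\widehat{M_B}=M_{B^\dagger},\qquad |\widehat R|_\infty\le N^{-1}\sum_{y,x}|R(y,x)|.
\end{equation}
The second statement also holds for the inverse transform. Both transforms preserve the class of real homogeneous matrices, since such matrices are invariant under $(y,x)\mapsto(-y,-x)$.

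For a real homogeneous matrix $R$, put $X_R(g)=h\langle U_g\Pi,R\rangle$. Then $\E_{g\in B}X_R(g)=\langle M_B,R\rangle$ and $X_R=X_{\Pi R\Pi}$. If $R=\Pi R\Pi$, then
\begin{equation}\label{X}
X_R(g)=h\sum_{x\in V}R(gx,x)=h(q-1)\sum_{x\in\cP}R(gx,x),
\end{equation}
and this formula makes sense for every $n\times n$ matrix $g$ over $\F_q$.

We shall use the following \emph{comparison principle}. Suppose that a non-negative function of $g$ is a sum of terms, each depending only on the images of four fixed vectors. Then its mean over $G$ is at most four times its mean over all matrices. Indeed, its means over $G$ and $\GL_n(\F_q)$ agree, and more than a quarter of all matrices are invertible.

\section{Moment estimates}

For a homogeneous set $\Omega\subset V^*\times V^*$, a \emph{hit} of $g$ in $\Omega$ is a pair $(gx,x)\in\Omega$ with $x\in\cP$. Let $Y_\Omega(g)$ be the number of hits. Its mean over $G$ is
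\[
\lambda(\Omega)=\frac{|\Omega|}{(q-1)(N-1)}.
\]
Write $Y=Y_\Omega$ and $\lambda=\lambda(\Omega)$. The group $G$ is transitive on independent pairs and on independent triples of vectors. The span of two vectors of $\cP$ contains $q-1$ further vectors of $\cP$. It follows that
\begin{equation}\label{fact}
\E\, Y(Y-1)\le2\lambda^2,\qquad \E\, Y(Y-1)(Y-2)\le4\lambda^3+2q\lambda^2.
\end{equation}

\begin{lemma}\label{hits}
Let $B$ have density $\mu$, let $\Omega=\{d_B\ge p\}$, and put
\[
m(p)=\frac1{(q-1)(N-1)}\sum_{(y,x)\in\Omega}d_B(y,x).
\]
If $p\ge3\mu^{1/2}$, then $m(p)\le2\mu$ and $\lambda(\Omega)\le2\mu/p$. If $p\ge4\mu^{2/3}$, then $m(p)\lesssim\mu+q\mu^2/p^2$.
\end{lemma}

\begin{proof}
We have $p\lambda\le m(p)=\E_{g\in G}1_BY$. Apply the Cauchy--Schwarz inequality to $1_B\max(Y-1,0)$ and H\"older's inequality to $1_B\max(Y-2,0)$. By (\ref{fact}), we get
\[
m(p)\le\mu+(2\mu)^{1/2}\lambda,\qquad
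m(p)\le2\mu+2\mu^{2/3}\big(\lambda+q^{1/3}\lambda^{2/3}\big).
\]
Both claims follow on substituting $\lambda\le m(p)/p$.
\end{proof}

The next lemma says that if every element of $B$ hits a sparse set, then $M_B$ is close to a non-negative matrix.

\begin{lemma}\label{pinned}
Let $B$ have density $\mu$, and suppose that every element of $B$ has a hit in the homogeneous set $\Omega$. Put $P=hH_B1_\Omega$, where the product is entrywise, and $T=M_B-P$. Then
\[
\|T\|^2\lesssim q\lambda(\Omega)/\mu,\qquad \|P\|\le\|M_B\|+\lambda(\Omega)^{1/2}.
\]
\end{lemma}

\begin{proof}
On $\Omega$ the matrix $T$ equals $-hJ$, and this part has squared norm at most $\lambda$ by (\ref{sizes}). This proves the second claim.

Let $T_0$ be the part of $T$ outside $\Omega$, where $T$ agrees with $M_B$, and let $R=\Pi T_0\Pi$. Since $\|T_0\|^2=\E_{g\in B}X_R$ and $Y\ge1$ on $B$, the Cauchy--Schwarz inequality and the comparison principle give
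\begin{equation}\label{cond}
\|T_0\|^4\le\mu^{-1}\E_{g\in G}YX_R^2\le\frac{4\lambda}{\mu}\max_{(y,x)\in\Omega,\ x\in\cP}\E(X_R^2\mid gx=y).
\end{equation}
In the last expression $g$ is a uniformly random matrix.

Fix such a pair $(y,x)$. By homogeneity, each row and each column of $T_0$ has squared norm at most $\|T_0\|^2/(q-1)$. Its mean over $V^*$ is therefore at most $\|T_0\|((q-1)(N-1))^{-1/2}$ in absolute value. As $T_0(y,x)=0$, it follows that $h(q-1)|R(y,x)|\le3\|T_0\|$.

Given $gx=y$, the variables $R(gz,z)$ with $z\in\cP\setminus\{x\}$ have mean zero, and their variances add up to at most $\|R\|^2/((q-1)N)$. Two of them are independent unless their indices and $x$ are linearly dependent. So each is correlated with at most $q$ of them, itself included. By (\ref{X}), the conditional expectation in (\ref{cond}) is at most $(9+q)\|T_0\|^2$. Thus $\|T_0\|^2\lesssim q\lambda/\mu$.
\end{proof}

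\begin{lemma}\label{fourth}
For every real homogeneous matrix $R$,
\[
\E_{g\in G}X_R^4\lesssim qN\big(|R|_\infty^2+|\widehat R|_\infty^2\big)\|R\|^2+q^2\|R\|^4.
\]
\end{lemma}

\begin{proof}
Replacing $R$ by $\Pi R\Pi$ multiplies $|R|_\infty$ and $|\widehat R|_\infty$ by at most $4$ and does not increase $\|R\|$. So we may assume that $R=\Pi R\Pi$. By the comparison principle, we may average over all matrices $g$.

Let $r=FR$. Then $r(\eta,x)$ vanishes if $\eta=0$ or $x=0$, and $r(\eta,tx)=r(t\eta,x)$ for $t\in\F_q^*$. By (\ref{X}), $X_R(g)=q^{-1/2}\sum_{\eta,x}r(\eta,x)\psi(-\eta\cdot gx)$. Hence
\[
q^2\,\E X_R^4=\sum\prod_{i=1}^4r(\eta_i,x_i),
\]
where the sum is over non-zero vectors with $\sum_i\eta_ix_i^\tp=0$. Let $L_x,L_\eta\subset\F_q^4$ be the row spaces of the matrices with columns $x_i$ and $\eta_i$, respectively. The condition of summation says that $L_x\perp L_\eta$.

By homogeneity, the terms with $\dim L_x=1$ add up to
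\[
(q-1)^3\sum_x\ \sum_{\eta_1+\dots+\eta_4=0}\ \prod_ir(\eta_i,x)=(q-1)^3N\sum_{y,x}R(y,x)^4.
\]
In the same way, the terms with $\dim L_\eta=1$ add up to $(q-1)^3N\sum\widehat R(\eta,\xi)^4$. These two sums give the first term of the lemma.

We have counted twice the terms in which both dimensions are $1$, and omitted those in which both are $2$. For each such term there is a two-dimensional space $L$ with $L_x\subset L\subset L_\eta^\perp$. There are at most $3q^4$ choices of $L$; fix one which occurs.

The four coordinate functionals are non-zero on $L$, as all $x_i\ne0$. No three of them are proportional on $L$, since otherwise $L$ would contain a standard basis vector and some $\eta_i$ would vanish. So the indices split into two pairs, say $\{1,2\}$ and $\{3,4\}$, each of which gives coordinates on $L$. Each pair then gives coordinates on $L^\perp$ as well. Thus a term is determined by $(\eta_1,x_1,\eta_2,x_2)$, and also by $(\eta_3,x_3,\eta_4,x_4)$. By the Cauchy--Schwarz inequality, the absolute values of the terms belonging to $L$ add up to at most $\|r\|^4=\|R\|^4$.
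\end{proof}

\begin{lemma}\label{levelone}
Let $B$ have density $\mu\le h^{-2/3}$, and suppose that $d_B\le p$ and $d_{B^\dagger}\le p$ everywhere. Then
\[
\|M_B\|^2\lesssim p/\mu+(\omega\mu)^{-2/3}+q\omega^2\mu^{-1/2}.
\]
\end{lemma}

\begin{proof}
Write $M=M_B$ and $\sigma=\|M\|$. Let $p_1=\mu^{1/2}/\omega$, so that $p_1\ge4\mu^{2/3}$. Let $P$ be the part of $M$ on $\{d_B\ge p_1\}$. Then $0\le P\le hH_B$ entrywise, and Lemma \ref{hits} gives $m(p_1)\lesssim q\omega^2\mu$. Treating separately the entries with $d_B\ge3\mu^{1/2}$, we get
\[
\|P\|^2\le\mu^{-2}\big(2\mu p+3\mu^{1/2}m(p_1)\big)\lesssim p/\mu+q\omega^2\mu^{-1/2}.
\]
The entries of $P$ add up to at most $hq\,m(p_1)/\mu$, so $|\widehat P|_\infty\lesssim hq^2\omega^2/N$ by (\ref{dual}). Define $Q$ by letting $\widehat Q$ be the corresponding part of $\widehat M=M_{B^\dagger}$. The same bounds hold for $\|Q\|^2$ and $|Q|_\infty$.

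We are done unless $\|P\|,\|Q\|\le\sigma/4$. In that case $R=M-P-Q$ satisfies $\langle M,R\rangle\ge\sigma^2/2$, $\|R\|\le2\sigma$ and
\[
|R|_\infty,\ |\widehat R|_\infty\lesssim\frac hN\Big(\frac{p_1}\mu+q^2\omega^2\Big).
\]
Since $\mu\langle M,R\rangle^4\le\E_{g\in G}X_R^4$, Lemma \ref{fourth} yields
\[
\mu\sigma^8\lesssim(\omega^{-2}\mu^{-1}+q^4\omega^4)\sigma^2+q^2\sigma^4.
\]
Hence $\sigma^2\lesssim(\omega\mu)^{-2/3}+(q^4\omega^4/\mu)^{1/3}+q\mu^{-1/2}$. The middle term is at most $q\omega^2\mu^{-1/2}$, because $q^2\le1/\mu$.
\end{proof}

\section{Large product-free sets - Proof of Theorem \ref{structure}}

Let $A$ be as in the theorem, and put
\[
\alpha=\mu(A),\qquad k=\alpha h\ge c,\qquad p_0=\frac{k}{q\omega}.
\]
Implied constants may depend on $c$. Note that $p_0\ge3\alpha^{1/2}$ by (\ref{sizes}), and that $A^{-1}$ and $A^\dagger$ are product-free.

\subsection{Dense cosets}

For $g\in A$, let $p(g)$ be the largest of the numbers $d_A(gx,x)$ and $d_{A^\dagger}(g^\dagger x,x)$, where $x\in V^*$.

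\begin{lemma}\label{dense}
All but $o(|A|)$ elements of $A$ satisfy $p(g)\ge p_0$.
\end{lemma}

\begin{proof}
Let $\gamma=\alpha^{1/3}\omega^{-2/3}+q\omega^2\alpha^{1/2}$. Suppose that $B\subset A$ has density $\mu$ and that $p(g)\le p$ on $B$. Then $d_B,d_{B^\dagger}\le p$ everywhere, so Lemma \ref{levelone} gives
\begin{equation}\label{sig}
\|M_B\|^2+1\lesssim(p+\gamma)/\mu.
\end{equation}
We cover the elements with $p(g)<p_0$ by $O(\log h)$ non-empty classes. Classes of density below $h^{-11/10}$ have total density $o(\alpha)$, and Lemma \ref{trace} applies to all the others.

The first class is $B=\{g\in A:p(g)<3\alpha^{1/2}\}$. By Lemma \ref{trace} and (\ref{sig}), $h\lesssim\|M_B\|^3\lesssim(\gamma/\mu)^{3/2}$. Therefore
\[
\mu/\alpha\lesssim\omega^{-2/3}+q\omega^2h^{-1/6}=o(1).
\]

Next, let $p=3\cdot2^i\alpha^{1/2}<p_0$ with $i\ge0$, and let $\Omega=\{d_A\ge p\}$. Consider the class $B$ of elements of $A$ which have a hit in $\Omega$ and satisfy $p(g)<2p$. By Lemma \ref{hits}, $\lambda(\Omega)\le2\alpha/p\le1$. Write $M=M_B=P+T$ as in Lemma \ref{pinned}. Then
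\[
\tr(MMM^\tp)=\tr(PPP^\tp)+\tr(TMM^\tp)+\tr(PTM^\tp)+\tr(PPT^\tp),
\]
and the first term on the right is non-negative. By Lemmas \ref{trace} and \ref{pinned} and by (\ref{sig}),
\[
h\lesssim\frac{p+\gamma}{\mu}\Big(\frac{q\alpha}{p\mu}\Big)^{1/2},
\quad\text{that is,}\quad
\Big(\frac\mu\alpha\Big)^{3/2}\lesssim\frac{q^{1/2}}k\big(p^{1/2}+\gamma p^{-1/2}\big).
\]
Summing the resulting bounds for $\mu/\alpha$ over $i$ gives two geometric series. They are controlled by the quantities
\[
\frac{(qp_0)^{1/2}}k\lesssim\omega^{-1/2},\qquad
\frac{q^{1/2}\gamma\alpha^{-1/4}}k\lesssim q^{1/2}h^{-1/12}+q^{3/2}\omega^2h^{-1/4}.
\]
Both are $o(1)$ by (\ref{sizes}). So these classes have total density $o(\alpha)$. The same argument applied to $A^\dagger$ covers the remaining elements with $p(g)<p_0$.
\end{proof}

From now on let $\Omega=\{d_A\ge p_0\}$ and $\Omega'=\{d_{A^\dagger}\ge p_0\}$. By Lemma \ref{hits}, $\lambda(\Omega),\lambda(\Omega')\le2q\omega/h$. Put
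\[
B=\{g\in A:Y_\Omega(g)=1\},\qquad B'=\{g\in A:Y_{\Omega'}(g^\dagger)=1\}.
\]
By (\ref{fact}), the elements with two or more hits in $\Omega$, or in $\Omega'$, have density $O(q^2\omega^2/h^2)=o(\alpha)$. So Lemma \ref{dense} gives
\begin{equation}\label{cover}
\mu(A\setminus(B\cup B'))=o(\alpha).
\end{equation}
Replacing $A$ by $A^\dagger$ if necessary, we assume that $\mu(B)\ge\alpha/3$. For a subset of $B$ or of $(B')^\dagger$ with density at least $\alpha/\omega$, the decomposition of Lemma \ref{pinned}, taken with respect to $\Omega$ or $\Omega'$, satisfies
\begin{equation}\label{PT}
\|P\|\lesssim(h\omega)^{1/2},\qquad\|T\|\lesssim q\omega.
\end{equation}
By (\ref{sizes}), a product of one norm of the first size and two of the second size is $o(h)$.

\subsection{A common centre}

Write $M_B=P+T$ as in Lemma \ref{pinned}. Each $g\in B$ has a unique hit $(gx,x)$; call $\langle x\rangle$ its source and $\langle gx\rangle$ its target. For $z\in\cP$, let $u(z)$ and $v(z)$ be the proportions of $B$ with source $\langle z\rangle$ and with target $\langle z\rangle$, respectively. The column sums of $P$ are the numbers $hu(z)$, and its row sums are the numbers $hv(z)$, each repeated $q-1$ times.

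Expand
\[
\tr(M_BM_BM_B^\tp)=\sum_{x,y,z}M_B(z,y)M_B(y,x)M_B(z,x)
\]
in terms of $P$ and $T$. The term without $T$ is non-negative. The terms with at least two factors $T$ are $o(h)$ by (\ref{PT}). In the three terms with one factor $T$, we use the entrywise bounds $P\ge0$ and $T\ge-h/(N-1)$. This gives
\[
\tr(M_BM_BM_B^\tp)\ge-\frac{h^3(q-1)}{N-1}\sum_{z\in\cP}\big(u(z)^2+u(z)v(z)+v(z)^2\big)-o(h).
\]
Since $D(q-1)\le N-1$, Lemma \ref{trace} implies that
\begin{equation}\label{uv}
\sum_{z\in\cP}\big(u(z)^2+u(z)v(z)+v(z)^2\big)\ge1-o(1).
\end{equation}

Let $a$ be the sum of those $u(z)$ which exceed $h^{-1/4}$, and define $b$ in the same way from $v$. Each of these sums has at most $h^{1/4}$ terms. The elements of $G$ which take one of the corresponding sources to one of the corresponding targets have density at most $h^{1/2}(q-1)/(N-1)=o(\alpha)$. Hence $a+b\le1+o(1)$.

The left side of (\ref{uv}) is at most
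\[
a^2+ab+b^2+4h^{-1/4}=(a+b)^2-ab+o(1),
\]
so $ab=o(1)$. Replacing $A$ by $A^{-1}$ inverts $B$ and $B'$ and exchanges $u$ with $v$. We may therefore assume that $b=o(1)$. Then $\max v=o(1)$, and (\ref{uv}) shows that $u(x_0)=1-o(1)$ for some $x_0\in\cP$. Put
\[
S=\{s\in V^*:d_A(s,x_0)\ge p_0\},\qquad B_1=\{g\in B:gx_0\in S\}.
\]
We have shown that $|B_1|=(1-o(1))|B|$.

We next prove that $\mu(B')<\alpha/\omega$. Suppose not. Write $M'=M_{B'}$, and now let $M_{B_1}=P+T$ be the decomposition of Lemma \ref{pinned}. Only the columns of $P$ indexed by $\langle x_0\rangle$ are non-zero. Each row sum of $P$ is therefore at most $h(q-1)/((N-1)\mu(B_1))=O(1)$, and these sums add up to $h(q-1)$. As $M'\ge-h/(N-1)$ entrywise, we get
\[
\tr(PM'P^\tp)\ge-O(1).
\]

Apply Lemma \ref{pinned} to $(B')^\dagger$ and take the inverse Fourier transform. By (\ref{dual}) and (\ref{PT}), this gives $M'=Q+T'$ with $|Q|_\infty\le hq/N$ and $\|T'\|\lesssim q\omega$. So the part of $M'$ in the rows and columns indexed by $\langle x_0\rangle$ has norm $O(q\omega)$. The traces $\tr(TM'P^\tp)$ and $\tr(PM'T^\tp)$ involve only this part of $M'$, and hence are $o(h)$. The same holds for $\tr(TM'T^\tp)$, since $\|M'\|\lesssim(h\omega)^{1/2}$. Altogether $\tr(M_{B_1}M'M_{B_1}^\tp)\ge-o(h)$, contrary to Lemma \ref{trace}.

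By (\ref{cover}), it follows that $gx_0\in S$ for all but $o(|A|)$ elements $g\in A$.

\subsection{Completion of the proof}

The stabilizer of $x_0$ is isomorphic to $\F_q^{n-1}\rtimes\SL_{n-1}(\F_q)$. Its non-trivial irreducible representations have degree at least $q^{n-2}$. For those which are trivial on $\F_q^{n-1}$ this follows from Theorem \ref{tzthm}. Any other contains all $q^{n-1}-1$ non-trivial characters of $\F_q^{n-1}$, as these form a single orbit.

For $s\in S$, choose $g_s\in G$ with $g_sx_0=s$, and write $A_{x\to y}=\{g\in A:gx=y\}$. Given $s,s'\in S$, apply Theorem \ref{gowers} in the stabilizer to the sets
\[
g_{s'}^{-1}A_{s\to s'}g_s,\qquad g_s^{-1}A_{x_0\to s},\qquad g_{s'}^{-1}A_{x_0\to s'}.
\]
This gives $d_A(s',s)\le q^{2-n}p_0^{-2}$. Since $|S|\le\alpha(N-1)/p_0$, the elements $g\in A$ with $gS\cap S\ne\emptyset$ have density at most
\[
\frac{|S|^2q^{2-n}}{(N-1)p_0^2}\le\frac{\alpha^2q^2}{p_0^4}=\frac{q^6\omega^4}{k^3h}\,\alpha=o(\alpha).
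\]
Thus all but $o(|A|)$ elements of $A$ lie in $\K(x_0,S)$, and Theorem \ref{structure} is proved.

\section{Pinned sets - Proof of Theorem \ref{extremal}}

In this section $n\ge4$, $j=\lfloor n/2\rfloor$ and $\varepsilon=q^{j+1-n}=q^{-\lfloor(n-1)/2\rfloor}$. A \emph{plane} is a two-dimensional linear subspace, and $g$ is a uniformly random element of $G$. The notation $o(1)$ refers to $q\to\infty$ with $n$ fixed.

\subsection{The constructions}\label{constr}

Let $U$ be a subspace of dimension $j+1$ containing $x_0$. Let $\mathcal E$ be the event that $gx_0\in U$ and $U+g^{-1}U=V$. Given that $gx_0\in U$, the space $g^{-1}U/\langle x_0\rangle$ is a uniformly random $j$-dimensional subspace of $V/\langle x_0\rangle$. Choosing a basis one vector at a time, we see that it maps onto $V/U$ with probability at least $\prod_{i\ge1}(1-q^{-i})$, since $\dim V/U\le j$. Hence
\begin{equation}\label{event}
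\Pr(\mathcal E)\gtrsim\varepsilon,\qquad \Pr(\mathcal E)=(1-o(1))\Pr(gx_0\in U)=(1+o(1))\varepsilon.
\end{equation}
On $\mathcal E$, the space $W=U\cap g^{-1}U$ contains $x_0$. It has dimension $1$ if $n$ is odd and $2$ if $n$ is even.

Left multiplication by the stabilizer of $U$ preserves $\mathcal E$ and $W$, and this stabilizer induces all of $\GL(U)$. Right multiplication by the stabilizer of $U$ and $x_0$ also preserves $\mathcal E$. This proves the following statement.

\medskip\noindent
$(*)$ \emph{Given $\mathcal E$, the space $W$ is uniformly distributed among the subspaces of $U$ of its dimension which contain $x_0$. Given also $W$, the restriction of $g$ to $W$ is a uniformly random injective linear map into $U$.}
\medskip

If $n$ is odd, take $S=U\setminus\langle x_0\rangle$. On $\mathcal E$ we have $S\cap g^{-1}S\subset S\cap W=\emptyset$. Given $\mathcal E$, the probability that $gx_0\in S$ is at least $1/2$ and tends to $1$.

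If $n$ is even, there are $(q^j-1)/(q-1)\ge3$ planes in $U$ through $x_0$. Colour half of them red, rounding up, and the others blue. Let $S$ be the union of the red planes with $\langle x_0\rangle$ removed. If $\mathcal E$ holds and $W$ is blue, then again $S\cap g^{-1}S\subset S\cap W=\emptyset$. By $(*)$, the events that $W$ is blue and that $gx_0\in S$ are independent given $\mathcal E$. Each has conditional probability at least $1/4$, and this probability tends to $1/2$.

In both cases $S$ is invariant under scalars, and (\ref{event}) gives the lower bounds of Theorem \ref{extremal}.

\subsection{A pinned second moment}

Now let $x_0$ and $S$ be arbitrary. For the upper bounds we may assume that $|S|>q$. For $y\in V^*$, let $\nu(y)$ be the number of planes $\langle y,s\rangle$ with $s\in S\setminus\langle y\rangle$, and put $e(y)=\Pr(gS\cap S=\emptyset\mid gx_0=y)$. Then
\begin{equation}\label{sum}
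\mu(\K(x_0,S))=\frac1{N-1}\sum_{y\in S}e(y).
\end{equation}

\begin{lemma}\label{avoid}
For every $y\in V^*$,
\[
e(y)\le\Big(1+\frac{(|S|-q)\max\{\nu(y),\nu(x_0)\}}N\Big)^{-1}.
\]
\end{lemma}

\begin{proof}
Write $\nu=\nu(y)$, and form $S_y$ by choosing one vector of $S\setminus\langle y\rangle$ in each of the $\nu$ planes. Condition on $gx_0=y$, and let $Z$ be the number of $s\in S\setminus\langle x_0\rangle$ with $gs\in S_y$. Each such $s$ is counted with probability $\nu/(N-q)$.

Two distinct vectors in the same plane through $x_0$ are never both counted. Any other two are both counted with probability
\[
\frac{\nu(\nu-1)}{(N-q)(N-q^2)}\le\Big(\frac\nu{N-q}\Big)^2,
\]
where we used $\nu(q^2-q)\le N-q$. So $\E Z^2\le\E Z+(\E Z)^2$, and the Cauchy--Schwarz inequality gives $\Pr(Z=0)\le1/(1+\E Z)$. This proves the bound with $\nu(y)$. The bound with $\nu(x_0)$ follows by considering $g^{-1}$.
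\end{proof}

The number $\nu(y)$ is the size of a radial projection of $S$. The next two subsections are related in spirit to the estimates for such projections in \cite{blp}, but do not use them.

\subsection{Odd dimensions}

Let $n=2j+1$. By (\ref{sum}), we may assume that $\kappa=|S|/q^{j+1}\ge1$. Put $b_y=\nu(y)/q^j$. Lemma \ref{avoid} gives $e(y)\le(1-q^{-j})^{-1}(1+\kappa b_y)^{-1}$. So both upper bounds follow from the inequality
\begin{equation}\label{odd}
\sum_{y\in S}\frac1{1+\kappa b_y}\le q^{j+1}.
\end{equation}

To prove it, let $\Lambda$ be the common kernel of $j$ linear forms, chosen uniformly and independently. Fix $y\in S$ and condition on $y\in\Lambda$. Each plane through $y$ then lies in $\Lambda$ with probability $q^{-j}$. So the variable $Z=|(S\cap\Lambda)\setminus\langle y\rangle|/q$ has mean at most $\kappa$, and $t=\Pr(Z>0)\le b_y$. By Jensen's inequality on the event $Z>0$, and since $(1-t)(\kappa-1)\ge0$,
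\[
\E\frac Z{1+Z}\le\frac{t\kappa}{t+\kappa}\le\frac{t\kappa}{1+t\kappa}\le\frac{\kappa b_y}{1+\kappa b_y}.
\]
As $|S\cap\Lambda|\le q(1+Z)$, it follows that
\[
1\ge\Pr(S\cap\Lambda\ne\emptyset)=\sum_{y\in S}q^{-j}\,\E\Big(\frac1{|S\cap\Lambda|}\,\Big|\,y\in\Lambda\Big)\ge\sum_{y\in S}\frac{q^{-j-1}}{1+\kappa b_y}.
\]
This is (\ref{odd}).

\subsection{Even dimensions}

Let $n=2j$. Since $\nu(y)\ge(|S|-q)/q^2$, Lemma \ref{avoid} gives
\begin{equation}\label{crude}
\sum_{y\in S}e(y)\le\min\Big\{|S|,\ \frac{|S|q^{2j+2}}{(|S|-q)^2}\Big\}\lesssim q^{j+1}.
\end{equation}
This is the uniform upper bound. It remains to find the constant. We may assume that $\sum_{y\in S}e(y)\ge q^{j+1}/4$, and implied constants may now depend on $n$.

By (\ref{crude}), $|S|$ has order $q^{j+1}$. Hence there is a set $S_1\subset S$ with $|S_1|\gtrsim q^{j+1}$ on which $e(y)\gtrsim1$. By Lemma \ref{avoid},
\begin{equation}\label{few}
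\nu(y)\lesssim q^{j-1}\quad\text{for all }y\in S_1\cup\{x_0\}.
\end{equation}

We claim that for $2\le i\le j+1$ there is an $i$-dimensional subspace $U_i$ with $|S_1\cap U_i|\gtrsim q^i$. For $i=2$ this follows from (\ref{few}) by averaging over the planes through $x_0$. Suppose that $U_i$ has been found with $i\le j$, so that $|S_1\setminus U_i|\gtrsim q^{j+1}$.

Let $y\in S_1\cap U_i$. By (\ref{few}) and the Cauchy--Schwarz inequality, there are $\gtrsim q^{j+3}$ pairs $s,s'\in S_1\setminus U_i$ with $s'\in\langle y,s\rangle$. Only $O(q^{j+2})$ of these pairs are linearly dependent. An independent pair determines $y$ up to a scalar, since $\langle s,s'\rangle\cap U_i=\langle y\rangle$. Summing over $y$, we find $\gtrsim q^{i+j+2}$ pairs with $s'\in U_i+\langle s\rangle$. Some $s$ occurs in $\gtrsim q^{i+1}$ of them, and we take $U_{i+1}=U_i+\langle s\rangle$. This proves the claim.

Put $U=U_{j+1}$ and $\theta=|S\cap U|/|U|\gtrsim1$. If $z\notin U$, then $\nu(z)\ge|S\cap U|/q\gtrsim q^j$. So $x_0\in U$ by (\ref{few}), and $e(y)=O(1/q)$ for $y\notin U$ by Lemma \ref{avoid}. Define $\mathcal E$ and $W$ as in Section \ref{constr}. By (\ref{event}) and (\ref{sum}),
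\[
\mu(\K(x_0,S))=\varepsilon\big(\Pr(g\in\K(x_0,S)\mid\mathcal E)+o(1)\big).
\]

Call a plane in $U$ through $x_0$ \emph{heavy} if it contains at least $q^{3/2}$ vectors of $S$, and let $f$ be the proportion of heavy planes. Counting $S\cap U$ plane by plane gives $\theta\le f+o(1)$.

Suppose that $W$ is heavy. Then it contains at least $q^{1/2}$ vectors of $S$, no two of them proportional. By $(*)$, each of them is mapped into $S$ with probability $\theta+o(1)$, and each pair with probability $\theta^2+o(1)$. By Chebyshev's inequality, $gS\cap S=\emptyset$ has conditional probability $o(1)$. If $W$ is not heavy, we use only that $gx_0\in S$ has conditional probability $\theta+o(1)$. Therefore
\[
\Pr(g\in\K(x_0,S)\mid\mathcal E)\le(1-f)\theta+o(1)\le f(1-f)+o(1)\le\frac14+o(1).
\]
Theorem \ref{extremal} follows, and with it Theorems \ref{main} and \ref{order}.

\end{document}
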